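\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=27mm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\ub}{\mathrm{ub}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pair}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Uniformly bounded representations of classical groups]
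{The theta correspondence for uniformly bounded representations
and the minimal decay of their matrix coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal rate of decay of matrix coefficients of uniformly bounded
Hilbert space representations of the split classical groups of rank at least two,
over real and $p$-adic fields.
For $\Sp_4$ the integrability exponent is $8$, whereas it is $4$ for unitary representations.
We also extend the Howe--Li classification of singular unitary representations
to uniformly bounded representations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In \cite{EM,KS1,KS2}, Ehrenpreis--Mautner and Kunze--Stein constructed
representations of semisimple groups on Hilbert spaces
which are uniformly bounded but not similar to unitary ones.
Much less is known about this larger class than about unitary representations,
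for which there are two basic quantitative results in higher rank.
First, by Cowling \cite{Co}, the matrix coefficients of all unitary representations
without invariant vectors decay at a common rate.
Optimal rates for classical groups were found by Howe \cite{Ho}, Li \cite{L3} and Oh \cite{Oh}.
Second, Howe \cite{Ho} and Li \cite{L1,L2} showed that the singular unitary representations
of a classical group are theta lifts from smaller groups.

In this paper, we solve the two corresponding problems for uniformly bounded representations.
Let $F$ be $\R$ or a finite extension of $\Q_p$.
We begin with the split groups
\[
G=\SL_n(F)\ (n\geq3),\qquad \Sp_{2n}(F)\ (n\geq3),\qquad \Spin_N(F)\ (N\geq5).
\]
The group $\Sp_4(F)$ appears as $\Spin_5(F)$.
Fix a Cartan decomposition $G=KTK$, where $T$ is a split maximal torus and
$K$ is a maximal compact subgroup, hyperspecial if $F\neq\R$.
For $g\in KtK$, let $a_1\geq a_2\geq\cdots$ be the absolute values of
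the eigenvalues of $t$ in the standard representation. Put
\[
\Phi_G(g)=
\begin{cases}
\prod_{i\leq n/2}(a_i/a_{n+1-i})^{-1/2}&\text{if }G=\SL_n(F),\\
(a_1\cdots a_n)^{-1}&\text{if }G=\Sp_{2n}(F),\\
(a_1\cdots a_{m-2})^{-1}&\text{if }G=\Spin_{2m}(F),\\
(a_1\cdots a_{m-2})^{-1}a_{m-1}^{-1/2}&\text{if }G=\Spin_{2m+1}(F).
\end{cases}
\]

\begin{thm}\label{decay}
Let $\ep>0$.
\begin{enumerate}
\item
If $\pi$ is a uniformly bounded representation of $G$ without nonzero invariant vectors,
and $\varphi,\varphi'\in C_c^\infty(G)$, then
\[
\|\pi(\varphi)\pi(g)\pi(\varphi')\|\ll \Phi_G(g)\,a_1^{\ep}\qquad(g\in G).
\]
\item
There exist such a representation $\pi$ and a $K$-fixed vector $v$ with
\[
\pair{\pi(g)v,v}\gg \Phi_G(g)\,a_1^{-\ep}\qquad(g\in G).
\]
\end{enumerate}
\end{thm}

Neither irreducibility nor admissibility is assumed.
Let $p_\ub(G)$ be the infimum of the numbers $p$ such that
$g\mapsto\pair{\pi(\varphi)\pi(g)\pi(\varphi')v,v'}$ lies in $L^p(G)$
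for all $\pi,\varphi,\varphi'$ as in (1) and all vectors $v,v'$.

\begin{cor}\label{exponent}
The exponent $p_\ub(G)$ is given as follows:
\[
\begin{array}{c|c|c|c|c|c}
G&\SL_n\ (n\geq3)&\Sp_{2n}\ (n\geq3)&\Spin_5=\Sp_4&\Spin_6,\ \Spin_7&\Spin_N\ (N\geq8)\\ \hline
p_\ub(G)&2(n-1)&2n&8&6&N-2
\end{array}
\]
\end{cor}

We compare this with earlier work.
For $\SL_n$ and $\Sp_{2n}$ with $n\geq3$, the function $\Phi_G$ is
also the optimal bound for unitary representations \cite{Ho,Oh}.
For $\Sp_4$ it is not.
If $b_1\geq b_2\geq1$ are the numbers $a_i$ formed with the four-dimensional representation,
then the unitary bound is $(b_1b_2)^{-1+\ep}$, with exponent $4$,
while $\Phi_G=(b_1b_2)^{-1/2}$.

Explicit bounds valid for all uniformly bounded representations follow from the work on
strong property (T) by Lafforgue \cite{La}, Liao \cite{Lia} and de Laat--de la Salle \cite{LS}.
For $\SL_3(\R)$ one gets $\min(a_1,a_3^{-1})^{-1/2}$ (see \cite{dlS}),
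and for $p$-adic $\Sp_4$ one gets $b_1^{-1/4}$.
Those methods also allow small exponential growth and many Banach spaces, which ours does not.
For $\SL_n$, our proof is the classical argument of \cite{HT}.
The main points of Theorem \ref{decay} are the symplectic and orthogonal cases.

The upper bound for $\Sp_{2n}$ depends on our second theorem, in which $G$ need not be split.
Let $V$ be a non-degenerate space of Witt index $m$, and
let $W$ be a non-degenerate space of dimension $r$, as in one of the following cases.
In Case (U), both spaces are over a quadratic extension of $F$.
\[
\begin{array}{c|c|c|c|l}
&V&G&W&\text{allowed values of }r\\ \hline
\text{(S)}&\text{symplectic}&\Mp(V)&\text{quadratic}&1\leq r\leq m-1\\
\text{(U)}&\text{hermitian}&\SU(V)&\text{skew-hermitian}&1\leq r\leq m-1\\
\text{(O)}&\text{quadratic}&\Spin(V)&\text{symplectic}&
r\text{ even},\ 2\leq r\leq m-2,\ \dim V\neq 2r+4
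\end{array}
\]
Let $G'$ be the isometry group of $W$.
In Case (O) with $\dim V$ odd, by a representation of $G'$ we always mean
a genuine representation of $\Mp(W)$.

The center of the unipotent radical of the stabilizer of a maximal isotropic subspace $X_m\subset V$
is dual to a space of forms on $X_m$ (see \S\ref{groups}).
Following Howe, we say that a uniformly bounded representation of $G$
has \emph{rank at most $r$} if the spectral measure of this center
is concentrated on forms of rank at most $r$.
We say that it has \emph{type $W$} if this measure is concentrated on
forms whose non-degenerate quotient is isometric to $W$.

\begin{thm}\label{theta}
Let $r$ be an allowed value.
\begin{enumerate}
\item
For each $W$ of dimension $r$, the theta lift $\sigma\mapsto\Theta(\sigma)$ of \S\ref{construction}
is an equivalence from the category of uniformly bounded representations of $G'$
to the category of uniformly bounded representations of $G$ of type $W$.
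The representation $\Theta(\sigma)$ is irreducible (resp.\ unitarizable) if and only if $\sigma$ is.
\item
Every uniformly bounded representation of $G$ of rank at most $r$ is
the direct sum of a multiple of the trivial representation and
finitely many theta lifts from spaces $W$ with $\dim W\leq r$.
\end{enumerate}
\end{thm}

The allowed values are all the nonzero singular ranks,
except the largest one for the split groups $\Spin_{4k}$.
We do not treat quaternionic groups,
and we do not classify the uniformly bounded representations which are not singular.

The lower bound for the spin groups comes from the following result.
Let $V$ be a quadratic space of dimension $N\geq5$ and Witt index at least $2$.
For $x\in i\R$, let $\pi_x$ be the unitary representation of $\Spin(V)$
on functions on the null cone which are homogeneous for the character $|\cdot|^{-(N-2)/2-x}$.

\begin{thm}\label{strip}
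There is a holomorphic family $R_x$, $|\re(x)|<1$, of uniformly bounded representations
of $\Spin(V)$ without nonzero invariant vectors such that $R_x\cong\pi_x$ for $x\in i\R$.
\end{thm}

We now outline the proofs.
In the unitary case, the theta lift carries an invariant inner product,
obtained by integrating matrix coefficients over $G'$ \cite{L1}.
There is no such inner product here.
We use instead two nested mixed models of the Weil representation,
attached to two maximal parabolic subgroups $P_r$ and $P_m$.
In each model, $\sigma$ enters the action of the parabolic subgroup only through a bounded cocycle.
The two models give the same Hilbert space, and
every element of $G$ is a product of boundedly many elements of $P_r\cup P_m$.
For the converse, we follow Howe's use of Mackey theory \cite{Ho},
and then show that every $P_r$-equivariant operator is $G$-equivariant.
Theorem \ref{strip} is proven in the same spirit.
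As in \cite{KS2}, we normalize $\pi_x$ so that a parabolic subgroup acts independently of $x$.
A partial Fourier transform then reduces the remaining simple reflection to $\SL_2$.

\subsection*{Notations}
We fix a non-trivial additive character $\psi$ of $F$,
and denote the normalized absolute value by $|\cdot|$.
Representations are strongly continuous and act on separable Hilbert spaces.
The space of $\pi$ is $\HH_\pi$, and $\pi$ is uniformly bounded if
$|\pi|=\sup_g\|\pi(g)\|$ is finite.
Morphisms are bounded intertwining operators, and
irreducible means topologically irreducible.
The regular representation is denoted by $\lambda$, and the point mass at $g$ by $\delta_g$.
Implied constants may depend on $\pi$, on $\ep$ and on the test functions,
but not on the group element.
The value of $\ep>0$ may change from line to line.

\section{Preliminaries}
In this section, we adapt some standard tools to uniformly bounded representations.

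\subsection{Spectral measures}
A uniformly bounded representation of an amenable group is unitary for an equivalent inner product.
Hence, if $\pi$ is uniformly bounded and $Z$ is a closed abelian subgroup,
then $\pi|_Z$ has an idempotent-valued spectral measure $E_Z$ on $\widehat Z$.
It does not depend on the inner product.
If $p$ normalizes $Z$, then $\pi(p)E_Z(B)\pi(p)^{-1}=E_Z(pB)$.
In particular, on an orbit of the normalizer, $E_Z$ is either zero
or has the same null sets as a quasi-invariant measure.

The first lemma is Mautner's phenomenon.

\begin{lem}\label{mautner}
Let $G$ be the group of $F$-points of a simply connected, absolutely almost simple group,
or a metaplectic group.
Let $U\subset G$ be the unipotent subgroup obtained from the upper triangular unipotent matrices
by a non-trivial algebraic homomorphism from $\SL_2$.
In a uniformly bounded representation of $G$, every $U$-fixed vector $v$ is $G$-fixed.
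\end{lem}
\begin{proof}
Use the invariant norm $\sup_g\|\pi(g)\cdot\|$, and put $f(g)=\|\pi(g)v-v\|$.
This function is continuous and bi-invariant under $U$.
In $\SL_2(F)$, the matrices with a given nonzero lower left entry $c$ form one double coset.
Letting $c\to0$, we see that $v$ is fixed by an element $a$
coming from $\mathrm{diag}(t,t^{-1})$ with $|t|\neq1$.
Since $f(u)=f(a^jua^{-j})$, the vector $v$ is fixed by the two opposite unipotent radicals
contracted by $a$ and $a^{-1}$.
These generate $G$ in the linear case \cite[Chapter I, \S\S1.5, 2.3]{Ma},
and hence also in the metaplectic case, since the cover does not split.
\end{proof}

\subsection{Imprimitivity}
Let $P$ be a second countable locally compact group and $Z$ be a closed normal abelian subgroup.
Let $\Omega=P\chi\subset\widehat Z$ be a locally closed orbit and $S$ be the stabilizer of $\chi$.
For a uniformly bounded representation $\rho$ of $S$, we define $\Ind_S^P(\rho)$
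by the formulas of unitary induction, computing the norm along a Borel section of $P\to\Omega$.
Another section changes the norm by a factor of at most $|\rho|$.
Hence $\Ind_S^P(\rho)$ is uniformly bounded.

The following is Mackey's theorem, with its usual proof.
Uniformly bounded systems of imprimitivity are also used in \cite{DV}.

\begin{lem}\label{mackey}
Induction is an equivalence from the uniformly bounded representations of $S$
on which $Z$ acts by $\chi$
to the uniformly bounded representations of $P$ for which $E_Z$ is concentrated on $\Omega$.
A unitary representation of $P$ of this kind is induced from a unitary representation.
\end{lem}
\begin{proof}
Let $\pi$ be such a representation of $P$. We may assume that $\pi|_Z$ is unitary.
The spectral multiplicity is $P$-invariant, so $\HH_\pi=L^2(\Omega;\HH)$ for a Hilbert space $\HH$.
The operator $\pi(p)$ differs from the unitary translation by $p$ by a decomposable operator.
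Thus, up to the Radon--Nikodym factor,
\[
(\pi(p)f)(p\xi)=c(p,\xi)f(\xi),\qquad \|c(p,\xi)^{\pm1}\|\leq|\pi|,
\]
with $c$ jointly measurable.
Put $B(h',h)=c(h'h^{-1},h\chi)$ for $h,h'\in P$.
Then $B(h'',h')B(h',h)=B(h'',h)$ almost everywhere, and $B(h's,hs)=B(h',h)$ for $s\in S$.
By Fubini's theorem, there is $h_0$ such that $b(h)=B(h,h_0)$ satisfies
$B(h',h)=b(h')b(h)^{-1}$ almost everywhere.
It follows that, for each $s\in S$, the operator $b(h)^{-1}b(hs)$ is
almost everywhere equal to a constant $\rho(s)$.
The map $\rho$ is a bounded, weakly measurable homomorphism, hence strongly continuous.
The map $f\mapsto[h\mapsto b(h)^{-1}f(h\chi)]$ is an isomorphism $\pi\cong\Ind_S^P(\rho)$.
It carries $E_Z$ to multiplication by characteristic functions, so $Z$ acts in $\rho$ by $\chi$.
If $\pi$ is unitary, then so are $b$ and $\rho$.

A morphism between two induced representations commutes with $E_Z$,
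so it is given by a bounded operator-valued function on $P$.
By $P$-equivariance, this function is almost everywhere equal to
a morphism of representations of $S$.
\end{proof}

If a closed subgroup $Q\supset Z$ of $P$ has an open orbit $Q\chi$ of full measure in $\Omega$,
then restriction of functions gives
\begin{equation}\label{restriction}
\Ind_S^P(\rho)|_Q\cong\Ind_{S\cap Q}^Q(\rho|_{S\cap Q}).
\end{equation}

\subsection{Majorizations}
The next lemma is a form of Herz's principle \cite{He}.

\begin{lem}\label{herz}
Let $\pi$ be a uniformly bounded representation of $H\ltimes Z$, with $Z$ abelian.
Suppose that $E_Z$ is absolutely continuous with respect to
an $H$-invariant $\sigma$-finite measure $\mm$ on $\widehat Z$.
Let $\lambda_\mm$ be the representation of $H$ on $L^2(\mm)$.
Then there is $C$ such that $\|\pi(f)\|\leq C\|\lambda_\mm(|f|)\|$ for all $f\in C_c(H)$.
\end{lem}
\begin{proof}
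We may assume that $\pi|_Z$ is unitary.
For $v\in\HH_\pi$, let $[v]\in L^2(\mm)$ be the square root of
the density of the measure $B\mapsto\|E_Z(B)v\|^2$.
Then $\|[v]\|=\|v\|$ and $|\pair{v,v'}|\leq\pair{[v],[v']}$.
Since $\|E_Z(B)\pi(h)v\|\leq|\pi|\,\|E_Z(h^{-1}B)v\|$, we have
$[\pi(h)v]\leq|\pi|\,\lambda_\mm(h)[v]$.
Hence $|\pair{\pi(h)v,v'}|\leq|\pi|\pair{\lambda_\mm(h)[v],[v']}$, and we integrate against $|f|$.
\end{proof}

\begin{lem}\label{fell}
Let $\tau$ be a tempered unitary representation of $H$, and $\sigma$ be a uniformly bounded one.
Then $\|(\tau\otimes\sigma)(f)\|\leq|\sigma|^2\|\lambda(f)\|$ for $f\in C_c(H)$.
\end{lem}
\begin{proof}
The representation $\tau$ is a $*$-homomorphism of the reduced $C^*$-algebra,
so it is contractive on all matrix algebras over it.
Applying this to the finite-dimensional compressions of $h\mapsto f(h)\sigma(h)$, we get
$\|(\tau\otimes\sigma)(f)\|\leq\|(\lambda\otimes\sigma)(f)\|$.
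Multiplication by $\sigma(h)^{-1}$ on $L^2(H;\HH_\sigma)$ carries
$\lambda\otimes\sigma$ to $\lambda\otimes1$.
\end{proof}

For $H=\SL_2(F)$, put $h_t=\mathrm{diag}(t,t^{-1})$.
If $f_0\geq0$ is bi-invariant under the maximal compact subgroup, then
$\|\lambda(f_0*\delta_h*f_0)\|=(\int f_0\Xi)^2\,\Xi(h)$,
where $\Xi$ is Harish-Chandra's function.
Hence, for $f,f'\in C_c(H)$,
\begin{equation}\label{Xi}
\|\lambda(|f|*\delta_{h_t}*|f'|)\|\ll|t|^{-1+\ep}\qquad(|t|\geq1).
\end{equation}

\subsection{Parabolic subgroups}\label{groups}
Let $V$, $G$ and $W$ be as in Theorem \ref{theta}.
Fix a flag $X_1\subset\dots\subset X_m$ of isotropic subspaces and
compatible decompositions $V=X_k\oplus V_k\oplus X_k^*$.
Let $P_k=M_kU_k$ be the stabilizer of $X_k$ in $G$.
Let $G_k\subset M_k$ be the group attached to $V_k$ in the same way as $G$ is attached to $V$.
Then $G_kU_k$ is the kernel of $P_k\to\GL(X_k)$.
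The image of this map contains $\SL(X_k)$, and it is all of $\GL(X_k)$ if $k<m$.

Let $Z_k\subset U_k$ be the subgroup acting trivially on $X_k^\perp$.
It is abelian and normal in $P_k$.
Using $\psi$, we identify $\widehat{Z_k}$ with the space $\BB_k$ of
forms on $X_k$ having the same symmetry as the form on $W$.
The inclusion $Z_k\subset Z_m$ is dual to restriction of forms.
We write $E_k=E_{Z_k}$. Rank and type are defined by means of $E_m$.

For $k\in\{r,m\}$, let $\Omega_k=\Omega_k(W)\subset\BB_k$ be the set of forms
whose non-degenerate quotient is isometric to $W$. It is a single $P_k$-orbit.
Put $Q=P_r\cap P_m$ and $X'=X_m\cap V_r$, so that $X_m=X_r\oplus X'$.
The group $Q$ is transitive on $\Omega_r$.
It is also transitive on the set of forms in $\Omega_m$ which are non-degenerate on $X_r$,
and this set is open and of full measure in $\Omega_m$.

The groups $P_r$ and $P_m$ are distinct standard maximal parabolic subgroups,
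so every simple reflection has a representative in one of them.
By the Bruhat decomposition, there is $\ell$ such that
\begin{equation}\label{generation}
G=(P_rP_m)^\ell.
\end{equation}

\subsection{Weil representations}\label{weil}
Fix a Weil representation $\omega$ of $G\times G'$ attached to $\psi$ \cite{Ku},
and let $\Sch$ be its space of Schwartz vectors.
For $k\in\{r,m\}$, put $Y_k=\Hom(X_k,W)$.
Let $(\omega_k,\HH_k)$ be the Weil representation attached to $(V_k,W)$.
The mixed model realizes $\omega$ on $L^2(Y_k;\HH_k)$, with the following properties.
See \cite{MVW}; explicit formulas can be found in \cite[\S7]{GI} and \cite[\S6.2]{At}.
\begin{itemize}
\item[(W1)]
For $g'\in G'$, we have $(\omega(g')\phi)(y)=\omega_k(g')\phi(g'^{-1}y)$.
\item[(W2)]
For $p\in P_k$, we have $(\omega(p)\phi)(y)=j(p)^{1/2}c(p,y)\phi(y\circ p)$.
Here $j(p)$ is the Jacobian of $y\mapsto y\circ p$, and $c(p,y)$ is a unitary operator on $\HH_k$.
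It is a scalar if $p\in M_k$ acts trivially on $V_k$.
\item[(W3)]
At the point $y$, the group $Z_k$ acts by the character $y^*\pair{\cdot,\cdot}_W\in\BB_k$,
and $G_k$ acts by $\omega_k$.
If $k=r$ and $y$ is bijective, then $U_r$ acts at $y$ by
the irreducible Heisenberg representation with this central character.
\item[(W4)]
The two models are nested.
With $Y'=\Hom(X',W)$, we have $Y_m=Y_r\times Y'$ and $\HH_r=L^2(Y';\HH_m)$.
\end{itemize}

\section{Proof of Theorem \ref{theta}}
We keep the notation of \S\ref{groups} and \S\ref{weil}.

\subsection{Construction of theta lifts}\label{construction}
Let $\sigma$ be a uniformly bounded representation of $G'$.
Note that $\omega\otimes\sigma$ always factors through the linear group.
For $k\in\{r,m\}$, let $Y_k^\circ\subset Y_k$ be the set of surjective maps.
The group $G'$ acts freely on it, and $y\mapsto y^*\pair{\cdot,\cdot}_W$ identifies
$G'\backslash Y_k^\circ$ with $\Omega_k$.
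We give $\Omega_k$ the quotient measure.
Consider the measurable functions $f\colon Y_k^\circ\to\HH_k\otimes\HH_\sigma$ such that
\[
f(g'y)=(\omega_k\otimes\sigma)(g')f(y),\qquad
\|f\|^2=\int_{\Omega_k}\|f(\iota(\beta))\|^2\,d\beta<\infty,
\]
where $\iota$ is a Borel section.
Another section changes the norm by a factor of at most $|\sigma|$.
Hence the formula (W2) defines a uniformly bounded representation of $P_k$ on this space.

If $\iota$ is a section for $k=r$, then $\iota(\Omega_r)\times Y'$ is a fundamental domain
for $G'$ in $Y_m^\circ$, up to a null set.
By (W4), the Hilbert spaces for $k=r$ and $k=m$ therefore coincide.
We denote this space by $\Theta(\sigma)$. It carries actions of both $P_r$ and $P_m$.

\begin{prop}\label{lift}
These actions extend to a uniformly bounded representation of $G$ of type $W$.
The formula
\[
I(\phi\otimes v)(y)=\int_{G'}(\omega(g')\phi)(y)\otimes\sigma(g')v\,dg'
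\]
defines a $G'$-invariant and $G$-equivariant map $I\colon\Sch\otimes\HH_\sigma\to\Theta(\sigma)$
with dense image.
\end{prop}
\begin{proof}
First take $k=m$, and put $\phi_0(y)=\|\phi(y)\|$.
This is a rapidly decreasing function on $Y_m\cong W^m$.
By unfolding,
\[
\|I(\phi\otimes v)\|^2\leq|\sigma|^2\|v\|^2
\int_{G'}\int_{Y_m}\phi_0(g'^{-1}y)\phi_0(y)\,dy\,dg'.
\]
Let $b_1\geq b_2\geq\dots\geq1$ be the Cartan coordinates of $g'$,
measured by the normalized absolute value of the field of scalars of $W$.
The inner integral is $O(\prod b_i^{-m})$, and the Haar density is $O(\prod b_i^{r})$.
Since $m>r$, the integral converges, and it is bounded by a continuous seminorm of $\phi$, squared.
So $I$ is well defined. It is $G'$-invariant, and it is $P_m$-equivariant by (W2).

For $k=r$ and $y\in Y_r^\circ$, the integral converges absolutely in $\HH_r\otimes\HH_\sigma$,
because $\phi$ is rapidly decreasing and $\|g'^{-1}y\|\gg\|g'^{-1}\|$.
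By Fubini's theorem, it defines the same element of $\Theta(\sigma)$.
Hence $I$ is also $P_r$-equivariant.

The Hilbert dual of $\Theta(\sigma)$ is the space $\Theta(\sigma^*)$,
where $\sigma^*(g')=\sigma(g'^{-1})^*$.
The pairing of $I(\phi\otimes v)$ with $f\in\Theta(\sigma^*)$ unfolds to
$\int_{Y_m}\pair{\phi(y)\otimes v,f(y)}\,dy$.
If this vanishes for all $\phi$ and $v$, then $f=0$. So the image of $I$ is dense.

By \eqref{generation}, the kernel of $I$ is $G$-stable, so $G$ acts on the image.
Each element of $G$ acts as a product of $2\ell$ operators coming from $P_r$ and $P_m$.
Hence the action extends to $\Theta(\sigma)$ and is uniformly bounded.
It is strongly continuous, since it is so on the image of $I$.
It has type $W$ by (W3).
\end{proof}

A morphism $A\colon\sigma_1\to\sigma_2$ gives a morphism $\Theta(A)=1\otimes A$.
If $\sigma$ is unitary, then $\Theta(\sigma)$ is unitary, and the construction is that of \cite{L1}.

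\subsection{Restriction to $P_r$}
Fix $y_r\in Y_r^\circ$, and put $y_m=(y_r,0)\in Y_m^\circ$.
Let $\beta_k\in\Omega_k$ be the image of $y_k$, and let $S_k\subset P_k$ be its stabilizer.
For $s\in S_k$, define $s'\in G'$ by $y_k\circ s=s'y_k$, and put
$\varpi_k(s)=c(s,y_k)\omega_k(s')$.
This is a unitary representation of $S_k$, and evaluation at $y_k$ shows that
\begin{equation}\label{fibre}
\Theta(\sigma)|_{P_k}\cong\Ind_{S_k}^{P_k}(\varpi_k\otimes\sigma).
\end{equation}
The map $s\mapsto s'$ gives $S_r/G_rU_r\cong G'$.
In Case (O) with $\dim V$ odd, each of the two tensor factors is a genuine representation of
the double cover of $S_k$ pulled back from $\Mp(W)$.
The same convention applies in the next lemma.

\begin{lem}\label{heisenberg}
The functor $\sigma\mapsto\Ind_{S_r}^{P_r}(\varpi_r\otimes\sigma)$ is an equivalence
from the uniformly bounded representations of $S_r/U_r$
to those of $P_r$ for which $E_r$ is concentrated on $\Omega_r$.
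A unitary representation of $P_r$ of this kind comes from a unitary $\sigma$.
\end{lem}
\begin{proof}
By Lemma \ref{mackey}, we have to consider representations $\rho$ of $S_r$
on which $Z_r$ acts by $\beta_r$.
We may assume that $\rho|_{U_r}$ is unitary.
By (W3) and the Stone--von Neumann theorem, $\HH_\rho=\HH_r\otimes\HH$,
where $U_r$ acts by $\varpi_r\otimes1$.
The operator $\rho(s)(\varpi_r(s)\otimes1)^{-1}$ commutes with $U_r$,
so it has the form $1\otimes\sigma(s)$.
Then $\sigma$ is a uniformly bounded representation which is trivial on $U_r$,
and it is unitary if $\rho$ is.
For the same reason, every morphism $\varpi_r\otimes\sigma_1\to\varpi_r\otimes\sigma_2$
has the form $1\otimes A$.
\end{proof}

\begin{lem}\label{onPr}
Let $\pi$ be a uniformly bounded representation of $G$ of type $W$.
Then $\pi|_{P_r}\cong\Theta(\sigma)|_{P_r}$ for some uniformly bounded representation $\sigma$ of $G'$.
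If $\pi$ is unitary, then $\sigma$ can be taken to be unitary.
\end{lem}
\begin{proof}
Almost every form in $\Omega_m$ restricts to a form in $\Omega_r$,
so $E_r$ is concentrated on $\Omega_r$.
By Lemma \ref{heisenberg}, we have $\pi|_{P_r}\cong\Ind_{S_r}^{P_r}(\rho)$ with $\rho=\varpi_r\otimes\sigma$.
In view of \eqref{fibre}, we only have to show that $\sigma$ is trivial on $G_r$.

Choose a Borel section of $P_r\to\Omega_r$ with values in $Q$.
Then $\pi|_{Z_m}$ is a direct integral of $Q$-conjugates of $\rho|_{Z_m}$.
Since $Q$ preserves ranks, the spectral measure of $\rho|_{Z_m}$ is concentrated on forms of rank $r$.

By (W3) and (W4), the group $Z_m$ acts in $\varpi_r$ through the forms
$y^*\pair{\cdot,\cdot}_W$ with $y=(y_r,y')$, $y'\in Y'$.
It acts in $\sigma$ through forms $\beta'$ on $X_m/X_r$.
The decomposition $X_m=X_r\oplus\ker(y)$ is orthogonal for $y^*\pair{\cdot,\cdot}_W+\beta'$,
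so this sum has rank $r+\mathrm{rank}(\beta')$.
Hence the spectral measure of $\sigma|_{Z_m}$ is concentrated at $\beta'=0$.
In other words, $\sigma$ is trivial on $Z_m\cap G_r$.
Since $r$ is an allowed value, $G_r$ is absolutely almost simple and
$Z_m\cap G_r$ contains a long root subgroup.
By Lemma \ref{mautner}, $\sigma$ is trivial on $G_r$.
\end{proof}

\begin{lem}\label{rigid}
Let $\pi_1$ and $\pi_2$ be uniformly bounded representations of $G$ of type $W$.
Then every $P_r$-morphism $A\colon\pi_1\to\pi_2$ is a $G$-morphism.
\end{lem}
\begin{proof}
Write $\pi_i|_{P_m}=\Ind_{S_m}^{P_m}(\rho_i)$.
By \eqref{restriction} and Lemma \ref{mackey} for $Q$,
the operator $A$ is induced by an $(S_m\cap Q)$-morphism $A_0\colon\rho_1\to\rho_2$.
The radical of $\beta_m$ is $X'$, so
\[
S_m=(S_m\cap Q)\cdot L,
\]
where $L\cong\Hom(X_r,X')$ is the unipotent subgroup of $\SL(X_m)\subset M_m$
acting trivially on $X'$ and on $X_m/X'$.

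We claim that $\rho_i$ is trivial on $L$.
Take $t\in M_m$ which acts trivially on $X_r$ and $V_m$, and acts on $X'$ by
a scalar in $F^{\times2}$ of absolute value less than $1$.
Then $t\in S_m\cap Q$ and $t'=1$.
By Lemma \ref{onPr}, we have $\pi_i|_Q\cong\Theta(\sigma_i)|_Q$ for some $\sigma_i$.
Hence $\rho_i\cong\varpi_m\otimes\sigma_i$ on $S_m\cap Q$, and $\rho_i(t)$ is a scalar by (W2).
For $u\in L$, we have $t^jut^{-j}\to1$ as $j\to\infty$,
while $\rho_i(t^jut^{-j})=\rho_i(u)$. This proves the claim.

It follows that $A_0$ is an $S_m$-morphism, so that $A$ is a $P_m$-morphism.
We conclude by \eqref{generation}.
\end{proof}

\subsection{Completion of the proof}
The functor $\Theta$ is fully faithful by \eqref{fibre} and Lemma \ref{heisenberg}.
It is essentially surjective by Lemmas \ref{onPr} and \ref{rigid}.
These lemmas also show that $\sigma$ is unitarizable if $\Theta(\sigma)$ is.
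A closed invariant subspace of $\Theta(\sigma)$ has type $W$,
so it is the image of a morphism $\Theta(A)=1\otimes A$ which is bounded below.
Now $1\otimes A$ is bounded below, zero, or surjective if and only if $A$ is.
This gives the assertion on irreducibility, and proves (1).

Let $\pi$ have rank at most $r$, and let $\dim W=r$.
A form of rank at most $r$ whose restriction to $X_r$ lies in $\Omega_r(W)$ belongs to $\Omega_m(W)$.
Conversely, almost every form in $\Omega_m(W)$ has this property. Therefore
\[
E_r(\Omega_r(W))=E_m(\Omega_m(W)).
\]
This idempotent commutes with $P_r$ and $P_m$, hence with $G$, and its image has type $W$.
There are finitely many $W$ of dimension $r$ up to isometry.
After removing the corresponding summands, we are left with a representation of smaller rank,
and we repeat the argument.
A representation of rank $0$ is trivial by Lemma \ref{mautner}.
This proves (2). \qed

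\section{Upper bounds}
In this section, we prove Theorem \ref{decay} (1).
Let $G$ and $\pi$ be as in that statement.

\subsection{Commuting subgroups}
\begin{lem}\label{commuting}
Let $H_1,\dots,H_k$ be mutually commuting algebraic subgroups of $G$, and
let $\Psi_i$ be a positive function on a subset $T_i\subset H_i$.
Suppose that $\|\pi(f)\pi(h)\pi(f')\|\ll\Psi_i(h)$ on $T_i$ for all $f,f'\in C_c(H_i)$.
Let $\CC\subset G$ be compact and $\varphi,\varphi'\in C_c^\infty(G)$. Then
\[
\|\pi(\varphi)\pi(bh_1\cdots h_kzb')\pi(\varphi')\|\ll\prod_i\Psi_i(h_i)
\]
for $h_i\in T_i$, $b,b'\in\CC$, and $z$ centralizing every $H_i$.
\end{lem}
\begin{proof}
Suppose that $F=\R$.
A parametrix of an elliptic operator of high order on $H_i$ expresses $\delta_1$ as
a finite sum of terms $D_i*f_i$,
with $D_i$ in the enveloping algebra and $f_i\in C_c(H_i)$.
Hence $\varphi*\delta_b$ is a finite sum of terms $\varphi_b*f_1*\dots*f_k$,
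where the $f_i$ do not depend on $b$ and $\|\varphi_b\|_1$ is bounded for $b\in\CC$.
If $F\neq\R$, the same holds with one term,
where $f_i$ is the normalized characteristic function of a small compact open subgroup of $H_i$.
We decompose $\delta_{b'}*\varphi'$ in the opposite order.
It remains to note that
\[
\pi(f_1)\cdots\pi(f_k)\,\pi(h_1\cdots h_kz)\,\pi(f_1')\cdots\pi(f_k')
=\pi(z)\prod_i\pi(f_i)\pi(h_i)\pi(f_i').\qedhere
\]
\end{proof}

\subsection{Type $A$}
Let $G=\SL_n(F)$. For $i\leq n/2$, let $H_i\cong\SL_2(F)$ act on the coordinates $i$ and $n+1-i$.
Since $n\geq3$, it lies in a subgroup $H_i\ltimes Z$, where $Z\cong F^2$ is a product of two root groups.
We have $E_Z(\{0\})=0$ by Lemma \ref{mautner}.
Since $H_i$ is transitive on $F^2\setminus\{0\}$, Lemma \ref{herz} applies with the Haar measure of $F^2$.
The representation $L^2(F^2)$ is induced from a unipotent subgroup, so it is tempered.
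By \eqref{Xi}, we may take $\Psi_i(h_t)=|t|^{-1+\ep}$.

The diagonal tori of the $H_i$, together with their common centralizer in $T$,
generate a cocompact subgroup of $T$.
Hence every $g\in G$ can be written as in Lemma \ref{commuting}, with a fixed $\CC$ and with
$h_i=h_{t_i}$, $|t_i|^2\asymp a_i/a_{n+1-i}$. This gives the bound.

\subsection{Type $C$}
Let $G=\Sp_{2n}(F)$ with $n\geq3$.
We regard $\pi$ as a representation of the metaplectic group, and
use the notation of \S\ref{groups} with $m=n$.
In each $P_n$-orbit of forms of rank at least $2$,
almost every form is non-degenerate on $X_2$. Therefore
\[
E_2(\{\text{degenerate forms}\})=E_n(\{\text{forms of rank}\leq1\}).
\]
This idempotent commutes with $P_2$ and $P_n$, hence with $G$.
By Theorem \ref{theta}, its image is a sum of trivial representations and
theta lifts with $\dim W=1$.
Such lifts are genuine, whereas $\pi$ factors through $\Sp_{2n}(F)$ and has no invariant vectors.
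So the idempotent is zero.

Thus $E_2$ is concentrated on the finitely many orbits $\Omega_2(W)$ with $\dim W=2$.
We apply Lemma \ref{heisenberg} with $r=2$ to each of them,
and choose sections with values over $\GL(X_2)$, which centralizes $G_2$.
By (W3), $\pi|_{G_2}$ is a finite direct sum of representations $\omega_2\otimes\sigma$,
with $\sigma$ uniformly bounded.

Since $n\geq3$, the group $\Sp(V_2)$ contains a long root subgroup $H\cong\SL_2(F)$.
The restriction $\omega_2|_H$ is a multiple of the Weil representation on $L^2(W)$.
Its coefficients for Schwartz vectors are $O(|t|^{-1})$ at $h_t$,
uniformly under translation by the maximal compact subgroup.
Hence it is tempered by \cite[Theorem 1]{CHH}.
By Lemma \ref{fell} and \eqref{Xi}, the hypothesis of Lemma \ref{commuting} holds for $H$
with $\Psi(h_t)=|t|^{-1+\ep}$.
The $n$ long root subgroups $\SL_2(F)$ are conjugate and commute with each other,
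and their product contains $T$. So Lemma \ref{commuting} gives the bound.

\subsection{Types $B$ and $D$}
Let $G=\Spin_N(F)$ with $N=2m+\kappa$, $\kappa\in\{0,1\}$.
Put $l=m-1$ and $H=\Spin(V_1)$.
The unipotent radical $Z$ of the stabilizer of $X_1$ is abelian, and
we identify $\widehat Z$ with $V_1$. We may choose coordinates such that
\[
q(\xi)=x_1y_1+\dots+x_ly_l+\kappa z^2\qquad(\xi\in V_1),
\]
where $z$ is omitted if $\kappa=0$.
Let $\|\xi\|$ be the maximum of the absolute values of the coordinates.
For $c\in F$, let $\mm_c$ be the Leray measure $|d\xi/dq|$ on $\{\xi\neq0\mid q(\xi)=c\}$.
It is $H$-invariant.

\begin{lem}\label{schur}
Let $h\in H$ be diagonal, with eigenvalues of absolute values $a_i^{\pm1}$ on the $i$-th plane,
where $a_1\geq\dots\geq a_l\geq1$. Put
\[
s=l-1+\kappa/2,\qquad \Psi(h)=(a_1\cdots a_{l-1})^{-1}a_l^{-\kappa/2}a_1^\ep.
\]
For a compact set $\CC\subset H$, we have, uniformly in $h$ and $\xi\neq0$,
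\[
\int_\CC\|hb\xi\|^{-s}\,db\ll\Psi(h)\|\xi\|^{-s}.
\]
\end{lem}
\begin{proof}
We may assume that $\|\xi\|=1$ and that $h$ expands each $x_i$.
The map $b\mapsto b\xi$ is a submersion from $H$ to the level set of $q$ through $\xi$.
By compactness, the image of $db|_\CC$ is supported where $\|\cdot\|\asymp1$,
and is bounded by a constant multiple of $\mm_{q(\xi)}$, uniformly in $\xi$.
In particular, $a_1^{-1}\ll\|hb\xi\|\ll a_1$.
We divide this range into $O(\log(2a_1))$ dyadic intervals.
If $\|hb\xi\|<R$, then $b\xi$ lies in the box
\[
B_R=\{|x_i|<A_i,\ |y_i|<C,\ |z|<C\},\qquad A_i=R/a_i,
\]
where $C$ depends only on $\CC$.
Hence it suffices to show that
\begin{equation}\label{box}
\sup_c\mm_c(B_R)\ll R^s\,\Psi(h)\qquad(R\gg a_1^{-1}).
\end{equation}

Let $d_i$ be the density of the push-forward of the Haar measure on
$\{|x_i|<A_i,\ |y_i|<C\}$ under $x_iy_i$.
It is supported in $|t|\leq CA_i$, where $d_i(t)\ll1+\log(CA_i/|t|)$.
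So $\|d_i\|_p\ll A_i^{1/p}$ for $1\leq p<\infty$.
The corresponding density $d_0$ for $z^2$ has bounded support and is $O(|t|^{-1/2})$.
So $d_0\in L^p$ for $p<2$.

The function $c\mapsto\mm_c(B_R)$ agrees almost everywhere with the convolution of these densities.
It is lower semicontinuous, since $B_R$ is open and $q$ is a submersion away from $0$.
Hence it is everywhere bounded by the $L^\infty$-norm of this convolution.
We now apply Young's inequality.
If $\kappa=0$, then $l\geq2$, and we get
\[
\mm_c(B_R)\ll\prod_{i\leq l-2}\|d_i\|_1\cdot\|d_{l-1}\|_{1/(1-\ep)}\|d_l\|_{1/\ep}
\ll A_1\cdots A_{l-1}\,(a_{l-1}/a_l)^\ep.
\]
If $\kappa=1$, we get
\[
\mm_c(B_R)\ll\prod_{i\leq l-1}\|d_i\|_1\cdot\|d_l\|_{2/(1-2\ep)}\|d_0\|_{2/(1+2\ep)}
\ll A_1\cdots A_{l-1}A_l^{1/2}\,(a_l/R)^\ep.
\]
Both estimates imply \eqref{box}.
\end{proof}

Let $\nu$ be a finite measure with the same null sets as $E_Z$.
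It is quasi-invariant under $H$, and $\nu(\{0\})=0$ by Lemma \ref{mautner}.
Put $\mm=\int\mm_c\,d(q_*\nu)(c)$. This is an invariant $\sigma$-finite measure.
Suppose that $\mm(B)=0$.
Then, for $\nu$-almost every $\xi$, we have $\mm_{q(\xi)}(B)=0$,
and so $b\xi\notin B$ for almost every $b\in H$.
By Fubini's theorem, $\nu(b^{-1}B)=0$ for some $b$, whence $\nu(B)=0$.
Thus Lemma \ref{herz} applies.

For $f,f'\in C_c(H)$, consider the positivity-preserving operator
$A=\lambda_\mm(|f|*\delta_h*|f'|)$ and the function $e(\xi)=\|\xi\|^{-s}$.
Lemma \ref{schur}, applied to $h^{-1}$ and to $h$, gives
$Ae\ll\Psi(h)e$ and $A^*e\ll\Psi(h)e$.
By Schur's test, $\|A\|\ll\Psi(h)$. Hence
\[
\|\pi(f)\pi(h)\pi(f')\|\ll\Psi(h).
\]
The diagonal torus of $H$ and the centralizer of $H$ in $T$ generate a cocompact subgroup of $T$.
Given $g\in G$, we use the Weyl group to place the coordinate $a_m$ on $X_1\oplus X_1^*$.
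Then $g=bhzb'$ as in Lemma \ref{commuting} with $k=1$,
where the coordinates of $h$ are comparable to $a_1,\dots,a_{m-1}$.
Since $l=m-1$, we have $\Psi(h)\asymp\Phi_G(g)a_1^\ep$.
This completes the proof of Theorem \ref{decay} (1). \qed

\section{Degenerate principal series and lower bounds}
In this section, we prove Theorem \ref{strip} and deduce the remaining assertions.
Fourier transforms are taken with respect to $\psi^{-1}$ and self-dual measures.

\subsection{The rank one case}
On $L^2(F)$, let $|D|^z$ be the Fourier multiplier $|\tau|^z$, and
put $(Jf)(u)=|u|^{-1}f(-1/u)$.
The following lemma is essentially due to Kunze--Stein \cite{KS1} and Sally \cite{Sa}.

\begin{lem}\label{rankone}
Let $\chi$ be a character of $F^\times$ with $\chi^2=1$. The unitary operators
\[
B_{\chi,x}=|D|^{-x/2}\circ\chi(u)|u|^{-x}\circ J\circ|D|^{x/2}\qquad(x\in i\R)
\]
extend to a holomorphic family of bounded operators for $|\re(x)|<1$.
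\end{lem}
\begin{proof}
For a unitary character $\mu$ of $F^\times$, put $Mf(\mu)=\int f(u)\mu(u)|u|^{1/2}d^\times u$.
Up to a constant, $M$ is an isometry onto $L^2(\widehat{F^\times})$.
Let $\gamma(s,\mu)$ be Tate's gamma factor \cite{Ta}.
For imaginary $z$, the local functional equation gives
\[
M(|D|^zf)(\mu)=\frac{\gamma(\frac12-z,\mu)}{\gamma(\frac12,\mu)}\,Mf(\mu|\cdot|^{-z}).
\]
Also, $M(\chi|\cdot|^{-x}Jf)(\mu)=\chi\mu(-1)\,Mf(\chi\mu^{-1}|\cdot|^x)$. Hence
\[
M(B_{\chi,x}f)(\mu)=\chi\mu(-1)\,
\frac{\gamma(\frac{1+x}2,\mu)}{\gamma(\frac12,\mu)}\cdot
\frac{\gamma(\frac12,\chi\mu^{-1})}{\gamma(\frac{1+x}2,\chi\mu^{-1})}\,Mf(\chi\mu^{-1}).
\]
In the strip $0<\re(s)<1$, the function $\gamma(s,\mu)$ has neither zeros nor poles.
Moreover, $|\gamma(s,\mu)|\asymp C(\mu)^{1/2-\re(s)}$,
uniformly in $\mu$ and locally uniformly in $s$.
Here $C(\mu)$ is the norm of the conductor if $F\neq\R$, and
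$C(\mathrm{sgn}^j|\cdot|^{it})=1+|t|$ if $F=\R$.
Since $C(\chi\mu^{-1})\asymp C(\mu)$, the multiplier is holomorphic in $x$ and
bounded in $\mu$, locally uniformly for $|\re(x)|<1$.
\end{proof}

\subsection{Proof of Theorem \ref{strip}}
Put $G=\Spin(V)$. Write the quadratic form on $V$ as
\[
u_1v_1+u_2v_2+q_0(y),
\]
where $q_0$ is a form of dimension $e=N-4$.
Put $\pair{y,y'}=q_0(y+y')-q_0(y)-q_0(y')$.
Let $V_1$ be the space of triples $z=(u,y,v)$, with the form $q(z)=uv+q_0(y)$.
We restrict functions on the null cone to the points
\[
(u_1,u_2,y,v_2,v_1)=(1,u,y,v,-q(z)).
\]
This realizes $\pi_x$ on $L^2(V_1)$ for $x\in i\R$.

Let $P$ be the stabilizer of the $v_1$-axis.
It acts through translations, isometries of $V_1$, and the dilations
$f(z)\mapsto|t|^{(N-2)/2+x}f(tz)$.
Let $A_x$ be the Fourier multiplier $|q(\xi)|^{-x/2}$, and put
\[
R_x(g)=A_x\pi_x(g)A_x^{-1}\qquad(x\in i\R).
\]
Translations and isometries commute with $A_x$,
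and conjugation by $A_x$ removes the factor $|t|^x$ from the dilations. Hence
\begin{equation}\label{constant}
R_x(p)=\pi_0(p)\qquad(p\in P).
\end{equation}

Let $w\in G$ be such that $w^{-1}$ acts by $(u_1,u_2,y,v_2,v_1)\mapsto(u_2,-u_1,y,-v_1,v_2)$.
It represents the unique simple reflection which is not in $P$, and
\[
(\pi_x(w)f)(u,y,v)=|u|^{-1-e/2-x}f\Bigl(-\frac1u,\ \frac yu,\ v+\frac{q_0(y)}u\Bigr).
\]
Define unitary operators $L$ and $\FF$ by
\begin{align*}
(Lf)(u,\zeta,\eta)&=\psi\Bigl(\frac{uq_0(\zeta)}\eta\Bigr)
\iint f(u,y,v)\,\psi(-\pair{y,\zeta}-\eta v)\,dy\,dv,\\
(\FF f)(u,\zeta,\eta)&=|\eta|^{-e/2}
\int\psi\Bigl(\frac{\pair{\zeta,\zeta'}}\eta\Bigr)f(u,\zeta',\eta)\,d\zeta'.
\end{align*}
Let $\gamma_0(t)$ be the Weil index of $\psi(tq_0)$.
It depends only on the class of $t$ in $F^\times/F^{\times2}$.

\begin{lem}\label{partial}
For $x\in i\R$, we have
\[
LA_xL^{-1}=|\eta|^{-x/2}|D|^{-x/2},\qquad
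L\pi_x(w)L^{-1}=\gamma_0(\eta u)\,|u|^{-x}\circ J\circ\FF,
\]
where $D$ and $J$ act in the variable $u$.
\end{lem}
\begin{proof}
Let $\tau$ be the variable dual to $u$.
The Fourier transform of $Lf$ in $u$, at $\tau$, is the full Fourier transform of $f$ at
$\xi=(\eta,\zeta,\tau-q_0(\zeta)/\eta)$.
Since $q(\xi)=\eta\tau$, the first identity follows.

For the second identity, we fix $u$ and $\eta$.
By unitarity, it suffices to consider functions which are Schwartz in the middle variable.
Put $f_1=Lf$. By Fourier inversion, $(L\pi_x(w)f)(u,\zeta,\eta)$ is equal to
\[
|u|^{-1-e/2-x}\,\psi\Bigl(\frac{uq_0(\zeta)}\eta\Bigr)
\iint\psi\Bigl(\frac\eta uq_0(y)+\Bigl\langle y,\frac{\zeta'}u-\zeta\Bigr\rangle
+\frac{q_0(\zeta')}{u\eta}\Bigr)f_1\Bigl(-\frac1u,\zeta',\eta\Bigr)\,d\zeta'\,dy.
\]
Weil's formula \cite{We} states that, as tempered distributions in $y'$,
\[
\int\psi(tq_0(y)+\pair{y,y'})\,dy=\gamma_0(t)\,|t|^{-e/2}\,\psi(-q_0(y')/t).
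\]
We apply it with $t=\eta/u$ and $y'=\zeta'/u-\zeta$. Then
\[
-\frac{q_0(y')}t=-\frac{q_0(\zeta')}{u\eta}+\frac{\pair{\zeta,\zeta'}}\eta-\frac{uq_0(\zeta)}\eta.
\]
The quadratic phases cancel, and we are left with
$\gamma_0(\eta u)|u|^{-1-x}(\FF f_1)(-1/u,\zeta,\eta)$.
\end{proof}

Since $F^\times/F^{\times2}$ is finite, we can write $\gamma_0=\sum_\chi c_\chi\chi$,
where $\chi$ runs over its characters.
The operator $\FF$ commutes with operators in the variable $u$ and with functions of $\eta$.
By Lemma \ref{partial},
\[
LR_x(w)L^{-1}=\sum_\chi c_\chi\,\chi(\eta)\circ\FF\circ B_{\chi,x}.
\]
By Lemma \ref{rankone}, $R_x(w)$ extends holomorphically to $|\re(x)|<1$.

By the Bruhat decomposition, every $g\in G$ is a product of boundedly many elements of $P\cup\{w\}$.
Together with \eqref{constant}, this shows that $R_x(g)$ extends holomorphically to the strip,
with a bound which is uniform in $g$ and locally uniform in $x$.
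The identities $R_x(gg')=R_x(g)R_x(g')$ and \eqref{constant} persist by analytic continuation.
If $g_j\to g$, then $\pair{R_x(g_j)f,f'}\to\pair{R_x(g)f,f'}$ for $x\in i\R$,
and hence in the whole strip by Vitali's theorem.
So $R_x$ is a weakly continuous representation, and therefore a strongly continuous one.
It has no nonzero invariant vectors, since the translations have none in $L^2(V_1)$. \qed

\subsection{Completion of the proof}
We return to the split groups of Theorem \ref{decay}.
Let $\rho$ now denote half the sum of the positive roots, and
let $\varphi_\nu$ be the spherical function with parameter $\nu$.
For real $\nu$, with dominant conjugate $\nu^+$, we have the standard lower bound
\begin{equation}\label{lower}
\varphi_\nu(t)\gg|t|^{\nu^+-\rho}\qquad(t\in T\text{ dominant}).
\end{equation}
Indeed, $\varphi_\nu=\varphi_{\nu^+}$, and $|t|^{\rho-\nu^+}\varphi_{\nu^+}(t)$ is
an integral over the opposite maximal unipotent subgroup of a positive function.
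On a compact neighborhood of the identity, this function is bounded below uniformly in $t$.

\begin{proof}[Proof of Theorem \ref{decay} (2)]
For $G=\SL_n(F)$ or $\Sp_{2n}(F)$, we take the unitary representation on $L^2$ of
the projective space of the standard representation.
It has no invariant vectors.
Its $K$-fixed unit vector has coefficient $\varphi_\nu$, where
\[
\nu=\Bigl(\frac{n-2}2,\frac{n-4}2,\dots,-\frac{n-2}2;\,0\Bigr)
\qquad\text{or}\qquad \nu=(n-1,\dots,1;\,0),
\]
respectively. In both cases, \eqref{lower} gives $\varphi_\nu\gg\Phi_G$.

Let $G=\Spin_N(F)$ with $N=2m+\kappa$, and put
\[
e_x=\int_KR_x(k)\,dk,\qquad
\nu_x=\Bigl(\frac N2-2,\frac N2-3,\dots,\frac N2-m;\,x\Bigr).
\]
For $x\in i\R$, the idempotent $e_x$ has rank one and
\[
e_xR_x(g)e_x=\varphi_{\nu_x}(g)\,e_x.
\]
Both statements hold in the whole strip.
The first holds because $e_x$ is norm-continuous in $x$, and the second by analytic continuation.
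After averaging the inner product over $K$, we obtain a $K$-fixed unit vector $v$ with
$\pair{R_x(g)v,v}=\varphi_{\nu_x}(g)$.
For $1/2\leq x<1$, we have
\[
\rho-\nu_x^+=(\underbrace{1,\dots,1}_{m-2},\ \kappa/2+1-x,\ 0).
\]
By \eqref{lower}, $\varphi_{\nu_x}(g)\gg\Phi_G(g)\,a_{m-1}^{-(1-x)}$.
It remains to take $1-x\leq\ep$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exponent}]
The spherical functions above are coefficients of the kind used to define $p_\ub(G)$,
as one sees by taking bi-$K$-invariant test functions.
By Theorem \ref{decay} and the integration formula for the Cartan decomposition,
$p_\ub(G)$ is the maximum of $\log|t|^{2\rho}/\log\Phi_G(t)^{-1}$
over the extremal rays of the Weyl chamber.
On the ray through $(1^k,0,\dots,0)$, taken modulo the center for $\SL_n$, this ratio is
\[
2\max(k,n-k),\qquad 2n-k+1,\qquad \frac{k(N-k-1)}{\min(k,(N-4)/2)}
\]
for $\SL_n$, $\Sp_{2n}$ and $\Spin_N$, respectively.
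Up to a diagram automorphism, these rays include all the extremal ones.
Taking the maximum over $k$ gives the table.
\end{proof}

\end{document}
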